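\documentclass{amsart}
\usepackage{amssymb,eucal}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mono}{Mono}
\DeclareMathOperator{\rk}{rk}
\newcommand{\runin}[1]{\bigskip\noindent{\it #1}}

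\begin{document}
\title{Grassmannians and holomorphic maps in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kirwan's stability theorem for holomorphic maps from a curve to a Grassmannian is extended to sources of arbitrary dimension. For projective spaces, quadrics, Grassmannians and their products, and for explicit cones of homotopy classes, a smooth Zariski open set of holomorphic maps has the homology of the space of continuous maps, through a range which tends to infinity. Outside a borderline case the same holds for homotopy groups. For a general smooth projective source, the only obstruction to making a family of maps holomorphic after stabilisation lies in $K$-theory. It vanishes for all surfaces, but not for all threefolds.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Segal \cite{Se} discovered that the holomorphic maps of high degree from a Riemann surface to a projective space carry the homology of the space of all continuous maps, through a range which grows with the degree. Kirwan \cite{Ki} extended this to Grassmannians, and many other targets have followed, among them flag manifolds and toric varieties \cite{Gra,BHMM,Hu,Gu}.

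Much less is known when the source has dimension $m>1$; see \cite[Question 29]{GW}. Mostovoy \cite{Mo} treated maps from $\PP^m$ to a projective space, Mostovoy and Munguia-Villanueva \cite{MV} maps from $\PP^m$ to a toric variety, and Aumonier \cite{Au2} maps from any smooth projective variety to a projective space. In all these cases a map is given by sections of line bundles. Grassmannians, considered early on by Havlicek \cite{Ha} for the source $\PP^1\times\PP^1$, bring in bundles of higher rank and their moduli. The extension of Kirwan's theorem to higher dimensional sources is posed as an open problem in \cite[\S1.2]{Au2}.

This article gives such an extension, for the Grassmannian of $r$-dimensional quotients of $\CC^{r+s}$ with $r,s\ge m$. The source is first taken to have a suitable exceptional collection, as $\PP^m$ does. We call a map \emph{regular} if the pull-back of the quotient bundle has a two-term resolution by this collection. On $\PP^1$ every map is regular; in higher dimensions the regular maps form a smooth open set, and there can be other components, of excess dimension. We prove that the regular maps approximate the continuous ones in homology as the multiplicities in the resolution grow. For $r,s>m$ they do so in homotopy, with an explicit linear range (Theorem \ref{main}). For the full space of holomorphic maps this gives a split surjection on homology in the same range; we do not know whether it is injective.

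We also consider an arbitrary smooth projective source. Here, for $r,s>m$, we determine which spheres of continuous maps can be made holomorphic after a stabilisation of the homotopy class (Theorem \ref{general}). The answer is given by the semi-topological $K$-theory of Friedlander and Walker \cite{FW1}. For every surface, the holomorphic maps then carry all the homology in a range. In contrast with the case of projective space, this fails in every homotopy class for a threefold with a non-zero holomorphic three-form.

The proofs correct a family of maps in one direction at a time, as in the removal of singularities of Gromov and Eliashberg \cite{GE}. After a perturbation, each correction is constrained at only finitely many points of the source, and so reduces to an interpolation problem. The bundles in an exceptional collection do not become more positive with respect to one another as the degree grows; the main point is that high multiplicity can take the place of positivity (Propositions \ref{rank} and \ref{jets}).

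\section{Maps to Grassmannians, and presentations of bundles}

Let $X$ be a connected smooth complex projective variety of dimension $m\ge1$, with a very ample line bundle $\cO(1)$. Let $Y$ be the Grassmannian of $r$-dimensional quotients of $\CC^N$, $N=r+s$, with its tautological sequence
$$0\to S\to\cO^N\to Q\to0.$$
We assume throughout that $r,s\ge m$. A map is \emph{$k$-connected} if it is bijective on $\pi_i$ for $i<k$ and surjective for $i=k$. It is \emph{homologically $k$-connected} if the same holds for integral homology.

Write $K^*(X)$ for topological $K$-theory. The Schubert cells show that $Y\to BU$ is $(2\min(r,s)+1)$-connected. The components $\Map_\alpha$ of the space of continuous maps $f:X\to Y$ are therefore indexed by the classes $\alpha=[f^*Q]\in K^0(X)$ of rank $r$, and
\begin{equation}\label{stable}
\pi_i(\Map_\alpha)=K^{-i}(X),\qquad 1\le i\le 2(\min(r,s)-m).
\end{equation}
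The subspace $\Hol_\alpha$ of holomorphic maps is the set of complex points of a quasi-projective scheme, with its analytic topology.

\runin{i) Presentations.}
Let $A,B$ be holomorphic bundles on $X$, of ranks $n$ and $c=n+r$. Denote by $\Mono(A,B)$ and $\Mono^\tp(A,B)$ the spaces of holomorphic and of continuous bundle maps which are injective on every fibre. A \emph{presentation} is a bundle map
$$(\varphi,u):A\oplus\cO^N\to B$$
such that, on every fibre, $\varphi$ is injective and $(\varphi,u)$ is surjective. In the bundle of all homomorphisms these two conditions fail in codimensions $r+1$ and $s+1$. A presentation gives a surjection $\cO^N\to B/\varphi(A)$, and so a map $X\to Y$ of class $\alpha=[B]-[A]$. Let $\cP\subset\cP^\tp$ be the spaces of holomorphic and of continuous presentations.

\begin{lemma}\label{fibration}
The map $\cP^\tp\to\Map_\alpha$ is a Serre fibration, and its fibre over $f$ is homotopy equivalent to the space of continuous isomorphisms $A\oplus f^*Q\to B$. If $A'$ is a direct summand of $A$, the restriction $\cP^\tp\to\Mono^\tp(A',B)$ is also a Serre fibration.
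\end{lemma}
\begin{proof}
Take a homotopy $f_\epsilon$ and a presentation $(\varphi,u)$ of $f_0$, all parametrised by a disk. Homotopy invariance identifies $f_\epsilon^*Q$ with $f_0^*Q$, so that $f_\epsilon$ is given by a surjection $\pi_\epsilon:\cO^N\to f_0^*Q$. If $\sigma$ is a continuous splitting of $B\to f_0^*Q$, then $(\varphi,u+\sigma(\pi_\epsilon-\pi_0))$ lifts the homotopy.

A point of the fibre over $f$ is an exact sequence $0\to A\to B\to f^*Q\to0$ together with a lift to $B$ of $\cO^N\to f^*Q$. An isomorphism $A\oplus f^*Q\to B$ is such a sequence together with a splitting. Both the lifts and the splittings form affine spaces, whence the equivalence. Finally, a homotopy of injections $A'\to B$ is induced by a homotopy of automorphisms of $B$ starting at the identity, and these act on $\cP^\tp$.
\end{proof}

\runin{ii) Admissible collections.}
We will build $A$ and $B$ from a fixed set of bundles.

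\begin{definition}\label{admissible}
A sequence $E_0,\dots,E_p$ of holomorphic bundles on $X$, together with an integer $0\le q<p$, is an \emph{admissible collection} if:
\begin{enumerate}
\item[(a)] $\Hom(E_i,E_i)=\CC$, $\Hom(E_i,E_j)=0$ for $i>j$, and $\Ext^l(E_i,E_j)=H^l(E_i)=0$ for all $i,j$ and all $l>0$;
\item[(b)] $K^1(X)=0$, and the classes $[E_i]$ form a basis of $K^0(X)$;
\item[(c)] $E_0$ and the $E_j$ with $j>q$ are line bundles; for $i\le q<j$, the bundles $E_j$ and $E_i^*\otimes E_j$ are globally generated, and $E_0^*\otimes E_j$ is very ample.
\end{enumerate}
\end{definition}

On $\PP^m$, for any $t\ge0$ and $0\le q<m$, one can take
\begin{equation}\label{beilinson}
E_i=\cO(t-q-1+i),\qquad i=0,\dots,m.
\end{equation}
Kapranov's collections \cite{Ka} give examples with $q=p-1$. On a Grassmannian these are the Schur functors of the tautological subbundle, indexed by the diagrams in the usual rectangle and ordered by decreasing size. On a quadric of dimension $m\ge2$ they are $\cO(1-m),\dots,\cO(-1)$, the spinor subbundles, and $\cO$. Both can be twisted by $\cO(t)$, $t\ge0$. External tensor products of collections with $q=p-1$ are again admissible, so products of these varieties are also covered.

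Given an admissible collection, choose positive integers $a_i$ such that
\begin{equation}\label{AB}
A=\bigoplus_{i\le q}E_i^{\oplus a_i},\qquad B=\bigoplus_{j>q}E_j^{\oplus a_j}
\end{equation}
satisfy $\rk B-\rk A=r$. The $a_i$ are, up to sign, the coordinates of $\alpha=[B]-[A]$, and they play the role of a multi-degree. We say that $f\in\Hol_\alpha$ is \emph{regular} if there is an exact sequence of holomorphic bundles
$$0\to A\to B\to f^*Q\to0.$$
As $H^1(A)=0$, sections of $f^*Q$ lift to $B$. The set $\Hol_\alpha^\reg$ of regular maps is thus the image of $\cP$.

For example, take $X=\PP^1$ and $t=0$. A globally generated bundle of rank $r$ and degree $a$ is the cokernel of an injection $\cO(-1)^a\to\cO^{a+r}$, so every map of positive degree is regular. On $\PP^2$, the two values of $q$ give the two resolutions of Gaeta type familiar from the theory of moduli of sheaves.

\section{From continuous sections to holomorphic sections}

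If $\Sigma$ is a closed subset of a holomorphic bundle $E$, we write $H^0(E\setminus\Sigma)\subset\Gamma(E\setminus\Sigma)$ for the spaces of holomorphic and of continuous sections which avoid $\Sigma$. They are open in $H^0(E)$ and in the Banach space $\Gamma(E)$.

To show that the inclusion is $k$-connected, one must deform each map of pairs
$$\sigma:(D^i,\partial D^i)\to(\Gamma(E\setminus\Sigma),H^0(E\setminus\Sigma)),\qquad i\le k,$$
through maps of pairs into $H^0(E\setminus\Sigma)$. Write $\sigma=w+g$, where $w$ takes its values in $H^0(E)$ and $g$ vanishes on $\partial D^i$. By uniform approximation we can take $w$ and $g$ to be smooth on $D^i\times X$. We are also free to add to $w$ any small constant element of $H^0(E)$.

We will use the following selection principle. Let $W$ be a finite dimensional vector space, and let $C\subset D^i\times W$ be open, with non-empty convex slices $C_\tau$ which contain $0$ for $\tau\in\partial D^i$. Then there is a smooth $h:D^i\to W$, vanishing on $\partial D^i$, with $h_\tau\in C_\tau$. Indeed, constants will do locally, $0$ will do near the boundary, and one patches with a partition of unity.

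\runin{i) Bundles of high degree.}
Recall that $E$ is \emph{$d$-jet ample} if $H^0(E)\to H^0(E|_Z)$ is onto for each subscheme $Z$ with ideal $\prod\mathfrak m_{x_\nu}^{k_\nu}$, where the points $x_\nu$ are distinct and $\sum k_\nu=d+1$. This holds for $E'(d)$ when $E'$ is globally generated. For homology one has the following theorem of Aumonier.

\begin{theorem}[{\cite[Theorem 2.13]{Au1}}, for jets of order zero]\label{aumonier}
Let $E$ be $d$-jet ample, $d\ge1$, and let $\Sigma\subset E$ be a closed algebraic subset of codimension at least $m+1$. Then $H^0(E\setminus\Sigma)\to\Gamma(E\setminus\Sigma)$ is an isomorphism on integral homology in degrees less than $d$.
\end{theorem}

In higher codimension there is a version for homotopy groups. It could be deduced from the sharper range in \cite{Au1}, but the direct proof is short and is the model for the next one.

\begin{proposition}\label{degree}
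Let $E=E'(t)$, with $E'$ globally generated and $t\ge0$. Let $\Sigma\subset E$ be a closed algebraic subset of codimension at least $m+1+e$, where $e\ge1$. Then $H^0(E\setminus\Sigma)\to\Gamma(E\setminus\Sigma)$ is $(2e(t+1)-1)$-connected.
\end{proposition}
\begin{proof}
Let $i<2e(t+1)$. Choosing sections $v_j$ which generate $E'$, we write $\sigma=w+\sum g_jv_j$, where the $g_j$ are smooth families of sections of $\cO(t)$ vanishing on $\partial D^i$. We make the terms holomorphic one at a time. Let $gv$ be one of them, and set $\sigma'=\sigma-gv$.

Let $\Sigma_v$ be the Zariski closure of the set of all $y+zv(x)$, with $y\in\Sigma\cap E_x$ and $z\in\cO(t)_x$. It has codimension at least $m+e$. Holomorphic sections of $E$ take arbitrary values at $t+1$ distinct points. Consider the triples consisting of $\tau\in D^i$, of $w_0\in H^0(E)$, and of $t+1$ distinct points at which $\sigma'_\tau+w_0$ meets $\Sigma_v$. They form a finite union of manifolds, of real dimension at most
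$$\dim_{\mathbb R}H^0(E)+i+2m(t+1)-2(m+e)(t+1)<\dim_{\mathbb R}H^0(E).$$
After adding a small generic $w_0$, then, each $\sigma'_\tau$ meets $\Sigma_v$ at no more than $t$ points.

Fix a metric on $\cO(t)$. Let $C_\tau$ be the set of $h\in H^0(\cO(t))$ such that, for all $x\in X$ and $z\in\cO(t)_x$,
$$|z-g_\tau(x)|\le|h(x)-g_\tau(x)|\quad\Longrightarrow\quad\sigma'_\tau(x)+zv(x)\notin\Sigma.$$
The condition is convex in $h$, and open in $(\tau,h)$ since $X$ is compact. It holds if $h$ agrees with $g_\tau$ at the points where $\sigma'_\tau$ meets $\Sigma_v$, and such an $h$ exists. On the boundary it holds for $h=0$. The selection principle gives $h_\tau$, and the linear homotopy from $g$ to $h$ stays away from $\Sigma$.
\end{proof}

\runin{ii) Bundles of high rank.}
The bundle $A^*\otimes B$ of \eqref{AB} does not become more jet ample as the $a_i$ grow. We now show that a large multiplicity serves just as well.

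\begin{proposition}\label{rank}
Let $A$ have rank $n$, and let $B=L_1\oplus\dots\oplus L_c$ be a sum of line bundles, with $c-n>m$. Suppose that each $A^*\otimes L_b$ is globally generated. Suppose also that $A$ has a direct summand $L^{\oplus a}$, $a\ge m$, where $L$ is a line bundle and each $L^*\otimes L_b$ is very ample. Then
$$\Mono(A,B)\to\Mono^\tp(A,B)$$
is $(2(a-m)+1)$-connected.
\end{proposition}
\begin{proof}
Put $W_b=H^0(A^*\otimes L_b)$. Consider finite sets of lines $V_\nu\subset A_{x_\nu}$, lying over distinct points $x_\nu$. Say that such a set is \emph{independent} if, for every $b$, the restriction
$$W_b\to\bigoplus_\nu\Hom(V_\nu,(L_b)_{x_\nu})$$
is onto. A \emph{circuit} is a minimal set which is not independent. By global generation a circuit has $\ell\ge2$ elements.

We first bound the dimension of the constructible set of circuits with $\ell$ elements. For some $b$, a circuit carries a linear relation, that is, a non-zero element of $\bigoplus_\nu V_\nu\otimes(L_b^*)_{x_\nu}$ which annihilates $W_b$. By minimality none of its components vanish, and so the relation, taken up to scale, determines the lines. Now the evaluation
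$$W_b\to\bigoplus_\nu(A^*\otimes L_b)_{x_\nu}$$
has rank at least $n+a$: each copy of $L$ contributes at least $2$, and the complementary summand at least its rank. The annihilator of its image then has dimension at most $(\ell-1)n-a$. The circuits thus form a set of complex dimension at most
$$\delta_\ell=\ell m+(\ell-1)n-a-1.$$

Now let $\varphi=(\varphi_1,\dots,\varphi_c)$ be a smooth family of injections over $D^i$, holomorphic on the boundary, with $i\le2(a-m)+1$. We make the rows holomorphic in turn; consider the row $\varphi_\beta$. Perturb the other $c-1$ rows by constant elements of the $W_b$. Their vanishing on $\ell-1$ lines of a given circuit imposes $(c-1)(\ell-1)$ independent conditions on the perturbation. We have
$$(c-1)(\ell-1)-\delta_\ell=(\ell-1)(c-n-m-1)+a-m+1>i/2.$$
After a small generic perturbation, therefore, there is no $\tau\in D^i$ for which these rows vanish on a circuit.

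Fix $\tau$, and let $V_x\subset A_x$ be the common kernel of the rows other than $\varphi_\beta$. As $\varphi$ is injective, $\varphi_\beta$ is injective on $V_x$, and so $\dim V_x\le1$. The non-zero $V_x$ contain no circuit, so every finite set of them is independent. It follows that they are finite in number, and that some element of $W_\beta$ agrees with $\varphi_\beta$ on all of them.

Write $\varphi_\beta=w+g$ as before, and let $C_\tau$ be the set of $h\in W_\beta$ such that
$$|(h-g_\tau)(v)|<|\varphi_\beta(v)|\quad\text{for all $x$ and all non-zero $v\in V_x$.}$$
We have just seen that $C_\tau$ is non-empty. It is convex, and contains $0$ on the boundary. The condition is open in $(\tau,h)$, because the pairs $(\tau,v)$ with $v$ a unit vector of some $V_x$ form a compact set. Select $h_\tau\in C_\tau$. During the linear homotopy from $g$ to $h$ the row stays injective on each $V_x$, and so $\varphi$ stays injective. Rows already treated remain holomorphic, and after $c$ steps we are done.
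\end{proof}

\runin{iii) Families.}
The spaces $H^0(E\setminus\Sigma)$ need not form a fibration when $E$ and $\Sigma$ vary. The following lemma gets around this. It comes from Weiss's lemma on microfibrations \cite{W}; for the homological form, compare \cite[Lemma 3.8]{AD} and its use in \cite{Au2}.

\begin{lemma}\label{families}
Let $\cW$ be a subbundle of finite rank of a Banach bundle $\cG$ over a metrisable space $T$. Let $\Omega\subset\cG$ be open, with non-empty fibres. If $\Omega_\tau\cap\cW_\tau\to\Omega_\tau$ is $k$-connected for each $\tau\in T$, where $k\ge0$, then so is $\Omega\cap\cW\to\Omega$. The same holds for homological connectivity.
\end{lemma}
\begin{proof}
Let $\Pi$ be the space of paths which lie in a fibre of $\Omega$ and start in $\cW$. It retracts by deformation onto $\Omega\cap\cW$. The end point map $\Pi\to\Omega$ is the restriction of a bundle of affine spaces to an open set, and so is a Serre microfibration. Its fibres are the homotopy fibres of the maps $\Omega_\tau\cap\cW_\tau\to\Omega_\tau$. A Serre microfibration with $(k-1)$-connected fibres is $k$-connected \cite[Proposition 2.6]{GR}, and this gives the first statement.

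For the second, replace $\cW$, $\cG$, $\Omega$ by $\cW\times\CC$, $\cG\times\CC$ and $(\Omega\times\CC)\cup(\cG\times\CC^*)$. By Mayer--Vietoris this shifts the homology of the pair $(\Omega,\Omega\cap\cW)$ up by two, both on fibres and on total spaces. Up to homotopy, the new fibres are joins of non-empty spaces with a circle, and so are simply connected. Whitehead's theorem now lets us apply the first statement, with $k+2$ in place of $k$.
\end{proof}

\section{Regular maps and deformation theory}

In this section and the next, $A$ and $B$ are given by \eqref{AB}.

\runin{i) Smoothness.}
Set $\hat A=A\oplus\cO^N$. Let $G$ be the group of pairs $(\beta,\gamma)$ of holomorphic automorphisms of $B$ and of $\hat A$, where $\gamma$ preserves $A$ and induces the identity on $\hat A/A$. It acts on $\cP$ and on $\cP^\tp$ by $(\varphi,u)\mapsto\beta(\varphi,u)\gamma^{-1}$, without changing the associated map to $Y$. By \ref{admissible}(a) its elements are block triangular, and it retracts by deformation onto
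$$G_0=\prod_{i=0}^pGL(a_i,\CC).$$

\begin{proposition}\label{smooth}
The set $\Hol_\alpha^\reg$ is a non-empty, smooth, irreducible Zariski open subset of $\Hol_\alpha$, and $\cP\to\Hol^\reg_\alpha$ is a principal $G$-bundle. A regular map has $H^l(f^*TY)=0$ for all $l>0$.
\end{proposition}
\begin{proof}
The bundle $\hat A^*\otimes B$ is globally generated, so the complement of $\cP$ in the vector space $\Hom(\hat A,B)$ is algebraic, of codimension at least
\begin{equation}\label{discriminant}
\min(r,s)+1-m\ge1.
\end{equation}
Take a point of $\cP$, with associated map $f$, and write $S,Q$ for $f^*S,f^*Q$. We have exact sequences
$$0\to A\to B\to Q\to0,\qquad 0\to S\to\hat A\to B\to0.$$
By \ref{admissible}(a), the higher Ext groups from $\hat A$ or $B$ to $A$ or $B$ vanish. The first sequence gives $\Ext^l(\hat A,Q)=\Ext^l(B,Q)=0$ for $l>0$, and the second then gives $H^l(f^*TY)=\Ext^l(S,Q)=0$. Thus $\Hol_\alpha$ is smooth at $f$. The same vanishing shows that both of the maps
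$$\Hom(\hat A,B)\to\Hom(\hat A,Q)\to\Hom(S,Q)$$
are onto. Up to sign, their composition is the differential of $\cP\to\Hol_\alpha$. This morphism is therefore smooth, and its image is open.

Let $(\varphi,u)$ and $(\varphi',u')$ define the same $f$, with quotient maps $\psi,\psi':B\to Q$. Since $\Hom(B,A)=\Ext^1(B,A)=0$, there is a unique endomorphism $\beta$ of $B$ with $\psi'\beta=\psi$. Exchanging the two presentations shows that it is invertible. It carries $\varphi(A)$ to $\varphi'(A)$, and $\beta u-u'$ takes its values in $\varphi'(A)$; these two facts determine $\gamma$. The fibres of our submersion are thus free $G$-orbits, and local sections trivialise it.
\end{proof}

The rest of $\Hol_\alpha$ can be quite different. On $\PP^2$, take
$$A=\cO(1)^{a_0}\oplus\cO(2)^{a_1},\qquad B=\cO(3)^c,$$
with $r\ge3$ and $a_1>3$, so that $\chi(S^*)=N-c$. By the Koszul relation, the class $\alpha-1$ has multi-degree $(a_0+3,a_1-3,c-1)$. The regular maps of this class to the Grassmannian of $(r-1)$-dimensional quotients of $\CC^{N-1}$ give maps in $\Hol_\alpha$, by adding a trivial summand. They form a family of dimension
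$$\chi(S^*\otimes Q)-\chi(S^*)=\dim\Hol^\reg_\alpha+c-N.$$
For $c>N$, then, $\Hol_\alpha$ is reducible, and the excess dimension grows with the degree.

\runin{ii) Jets and codimensions.}
We next show that a cokernel is highly jet ample outside a set of high codimension. Write $A=A'\oplus E_0$. For $\varphi'\in\Mono(A',B)$, let $Q'$ be the cokernel, a bundle of rank $r+1$.

\begin{proposition}\label{jets}
Let $L$ be $E_0$ or $\cO$. The set of $\varphi'$ for which $L^*\otimes Q'$ is not $d$-jet ample lies in a closed algebraic subset of $\Mono(A',B)$ of codimension at least $a_0-C$, where $C$ depends only on $d,m,p,r$.
\end{proposition}
\begin{proof}
The subschemes $Z$ in the definition of jet ampleness form finitely many families, of dimension at most $m(d+1)$, and their lengths are at most some $l_0=l_0(d,m)$. Let $\omega_Z$ be the $\cO_Z$-module $\Hom_\CC(\cO_Z,\CC)$. For a bundle $F$, the dual of $H^0(F|_Z)$ is $F^*\otimes\omega_Z$.

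If jet ampleness fails at $Z$, then $H^0(L^*\otimes B)\to H^0(L^*\otimes Q'|_Z)$ is not onto. There is then a non-zero $\lambda\in L\otimes B^*\otimes\omega_Z$ which annihilates $H^0(L^*\otimes B)$ and satisfies
\begin{equation}\label{linear}
\lambda\circ\varphi'=0\quad\text{in }L\otimes(A')^*\otimes\omega_Z.
\end{equation}
For $j>q$, let $\Lambda_j\subset L\otimes E_j^*\otimes\omega_Z$ be the $\CC$-span of the $a_j$ components of $\lambda$ of type $j$. Set $\rho=\max_j\dim\Lambda_j$, so that $1\le\rho\le l_0$. Choosing first $Z$, then the $\Lambda_j$, then the components, we see that the pairs $(Z,\lambda)$ with given $\rho$ form a constructible set of dimension at most
$$m(d+1)+pl_0^2+c\rho.$$

Fix such a pair, and a $j$ with $\dim\Lambda_j=\rho$. The image of the linear map $\varphi'\mapsto\lambda\circ\varphi'$ contains the span of $H^0((A')^*\otimes E_j)\cdot\Lambda_j$, which is a direct sum over the summands of $A'$. A summand $E_i$ contributes at least $\rho\rk E_i$ to its dimension, since $E_i^*\otimes E_j$ has global sections forming a frame along $Z$.

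We claim that a summand $E_0$ contributes at least $\rho+1$. Let $M=E_0^*\otimes E_j$, and choose $\sigma_0\in H^0(M)$ with no zeros on $Z$. If the claim fails, then $\sigma\Lambda_j\subset\sigma_0\Lambda_j$ for all $\sigma\in H^0(M)$. As $M$ is very ample, the ratios $\sigma/\sigma_0$ generate the algebra $\cO_Z$, and so $\Lambda_j$ is an $\cO_Z$-submodule. But $\Lambda_j$ annihilates the global sections of $L^*\otimes E_j$, and these generate $(L^*\otimes E_j)|_Z$ as a module. Hence $\Lambda_j=0$, a contradiction.

Equation \eqref{linear} thus imposes at least $(n-1)\rho+a_0-1$ independent conditions on $\varphi'$. Since $c=n+r$, the $\varphi'$ which satisfy it for some $(Z,\lambda)$ form a constructible set of codimension at least
$$a_0-1-(r+1)l_0-m(d+1)-pl_0^2,$$
and we take its closure.
\end{proof}

\section{Stability}

Set $a=\min_ia_i$. We compare first the presentations, and then the maps.

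\runin{i) The spaces of presentations.}

\begin{proposition}\label{presentations}
(1) For each $k\ge0$, the inclusion $\cP\to\cP^\tp$ is homologically $k$-connected as soon as $a$ exceeds a constant depending only on $k,m,p,r$.

(2) Suppose that $r,s>m$, that $a\ge m$, and that $B(-t)$ is globally generated, with $t\ge0$. Then the inclusion is $\kappa$-connected, where
\begin{equation}\label{kappa}
\kappa=\min\{\,2(a-m)+1,\ 2(s-m)(t+1)-1\,\}.
\end{equation}
\end{proposition}
\begin{proof}
We begin with (2). Let $\cP'$ be the space of presentations with $\varphi$ holomorphic and $u$ continuous. For fixed $\varphi$, the section $u$ of $B^{\oplus N}$ must avoid a closed algebraic subset of codimension $s+1$. By Proposition \ref{degree} with $e=s-m$, and Lemma \ref{families} with $T=\Mono(A,B)$, the inclusion $\cP\to\cP'$ is $(2(s-m)(t+1)-1)$-connected. On the other hand, $\cP'$ is the restriction to $\Mono(A,B)$ of the fibration $\cP^\tp\to\Mono^\tp(A,B)$. By Proposition \ref{rank}, $\cP'\to\cP^\tp$ is $(2(a-m)+1)$-connected.

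For (1), let $U\subset\Mono(A',B)$ be the complement of the two closed sets given by Proposition \ref{jets} for $d=k+1$. Let $\cP_U$ and $\cP^\tp_U$ be the parts of $\cP$ and $\cP^\tp$ lying over $U$. The complements of $U$ in $\Mono(A',B)$ and of $\cP_U$ in $\cP$ have codimension at least $a-C$ in smooth varieties, so both inclusions are $k$-connected for $a$ large. As $\rk B-\rk A'=r+1>m$, Proposition \ref{rank} applies to $A'$. Hence $U\to\Mono^\tp(A',B)$ is $k$-connected for $a$ large, and by Lemma \ref{fibration} so is $\cP_U^\tp\to\cP^\tp$.

It remains to compare $\cP_U$ with $\cP_U^\tp$. Fix $\varphi'\in U$, and put $F=E_0\oplus\cO^N$. A map $F\to B$ completes $\varphi'$ to a presentation exactly when the induced map $F\to Q'$ is everywhere injective on $E_0$ and everywhere surjective. This excludes a closed algebraic subset $\Sigma\subset F^*\otimes Q'$ of codimension $\min(r,s)+1\ge m+1$. The projection from maps $F\to B$ to maps $F\to Q'$ is a split linear surjection, both for continuous maps and, since $\Ext^1(F,A')=0$, for holomorphic ones. Up to homotopy, the inclusion of the fibres over $\varphi'$ is then
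$$H^0((F^*\otimes Q')\setminus\Sigma)\to\Gamma((F^*\otimes Q')\setminus\Sigma).$$
By the choice of $U$, the bundle $F^*\otimes Q'$ is $(k+1)$-jet ample. Theorem \ref{aumonier} and Lemma \ref{families} show that $\cP_U\to\cP^\tp_U$ is homologically $k$-connected, and (1) follows.
\end{proof}

\runin{ii) The space of continuous maps.}
Here we use the fact that the $E_i$ form a basis. For a $G$-space $Z$, write $Z_{hG}=EG\times_GZ$.

\begin{proposition}\label{borel}
The map $\cP^\tp_{hG}\to\Map_\alpha$ is $2a$-connected.
\end{proposition}
\begin{proof}
By Lemma \ref{fibration} it is a Serre fibration with fibre $\Phi_{hG}$, where $\Phi$ is the fibre of $\cP^\tp$ over a map $f$. It is enough to show that an orbit map $G_0\to\Phi$ is bijective on $\pi_i$ for $i<2a$, as $\Phi_{hG}$ is then $(2a-1)$-connected.

We have $c=n+r\ge a+m$, so $B$ is in the stable range, and there is a continuous isomorphism $A\oplus f^*Q\cong B$. With this, Lemma \ref{fibration} identifies $\Phi$ up to homotopy with the group $\Aut^\tp(B)$ of continuous automorphisms, and the orbit map with
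$$(g_A,g_B)\mapsto g_B\circ(g_A^{-1}\oplus1).$$
Let $i<2a$. Then $i+2m<2c$, and clutching gives
$$\pi_i(\Aut^\tp(B))=K^{-i-1}(X),\qquad\pi_i(G_0)=K^{-i-1}(\mathrm{pt})^{p+1}.$$
In these terms the orbit map is
$$(x_0,\dots,x_p)\mapsto\sum_{j>q}x_j[E_j]-\sum_{j\le q}x_j[E_j].$$
This is an isomorphism, by \ref{admissible}(b) and Bott periodicity.
\end{proof}

\runin{iii) The stability theorem.}
Putting the pieces together, we obtain:

\begin{theorem}\label{main}
Let $X$, of dimension $m$, carry an admissible collection. Let $r,s\ge m$, let $\alpha=[B]-[A]$ be as in \eqref{AB}, and let $a=\min_ia_i$. Consider the inclusion
$$I:\Hol^\reg_\alpha\to\Map_\alpha.$$

(1) For each $k\ge0$, $I$ is homologically $k$-connected as soon as $a$ exceeds a constant depending only on $k,m,p,r$. If $r,s>m$, it is then $k$-connected.

(2) If $r,s>m$, $a\ge m$, and $B(-t)$ is globally generated with $t\ge0$, then $I$ is $\kappa$-connected, with $\kappa$ given by \eqref{kappa}.
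\end{theorem}
\begin{proof}
By Proposition \ref{smooth}, $I$ is equivalent to the composition
$$\cP_{hG}\to\cP^\tp_{hG}\to\Map_\alpha.$$
The first arrow is a map of bundles over $BG$, and so is as highly connected as $\cP\to\cP^\tp$, in homotopy or in homology. Propositions \ref{presentations} and \ref{borel} now give (2), and the first half of (1).

If $r,s>m$, then $\cP$ is simply connected by \eqref{discriminant}, and so is $\Hol^\reg_\alpha$, since $G$ is connected. By \eqref{stable}, $\pi_1(\Map_\alpha)=K^{-1}(X)=0$. Whitehead's theorem gives the second half of (1).
\end{proof}

In particular, in the range of (1), $H_i(\Hol_\alpha)\to H_i(\Map_\alpha)$ is a split surjection for $i<k$. For $X=\PP^1$ and $t=0$ one recovers stability for rational curves in a Grassmannian. For higher projective spaces, the collection \eqref{beilinson} with $q=m-1$ gives:

\begin{corollary}
Let $r,s>m$ and $t\ge0$, and let $b_1,\dots,b_m\ge a\ge m$. The holomorphic maps $f:\PP^m\to Y$ for which there is an exact sequence
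$$0\to\bigoplus_{j=1}^m\cO(t-j)^{b_j}\to\cO(t)^{r+\sum b_j}\to f^*Q\to0$$
form a smooth Zariski open set. Its inclusion into the corresponding component of the space of continuous maps is an isomorphism on $\pi_i$ for
$$i\le\min\{2(a-m),\ 2(s-m)(t+1)-2\}.$$
\end{corollary}

\section{General varieties and $K$-theory}

We now let $X$ be any connected smooth projective variety.

\runin{i) Holomorphic classes.}
Let $Z$ be a finite connected complex. A continuous map $F$ from $Z$ to the space of maps of $X$ into a Grassmannian gives a bundle $F^*Q$ on $Z\times X$. We call a class in $K^0(Z\times X)$ \emph{holomorphic} if it is a difference $[F_1^*Q]-[F_2^*Q]$, where $F_1,F_2$ are continuous families of holomorphic maps, into Grassmannians of any size.

The holomorphic classes form a subring, which contains $K^0(Z)$. It also contains the class of any holomorphic bundle $E$ on $X$: for $j$ large, $E$ is a subbundle of a globally generated bundle $E(j)^{\oplus M}$, and the quotient is globally generated too. Integral combinations of such classes $[E]$ will be called \emph{algebraic}.

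Say that $X$ has \emph{property (H)} if, for every $Z$, each class in $K^0(Z\times X)$ which vanishes on the slices $\{z\}\times X$ is holomorphic. By the K\"unneth formula this holds if $K^1(X)=0$ and $K^0(X)$ is free on algebraic classes, as for flag manifolds and toric varieties.

More examples come from the work of Friedlander and Walker \cite{FW1,FW2}. Their semi-topological $K$-theory space is the group completion of the space of holomorphic maps from $X$ to Grassmannians, and is a mapping telescope of maps which add fixed bundles. A map from $Z$ into it therefore gives a holomorphic class. It follows that (H) holds whenever
$$K_i^{\mathrm{sst}}(X)\to K^{-i}(X)$$
is an isomorphism for all $i\ge1$. By \cite{FHW}, this is so for all smooth projective curves, surfaces and rational threefolds.

\runin{ii) Stabilisation.}
On a curve one stabilises by adding poles. Here we add the class of the structure sheaf of a divisor, and twist. For an algebraic class $\xi$ of rank $r$, set
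\begin{equation}\label{stabilised}
\alpha=\bigl(\xi+a(1-[\cO(-d)])\bigr)\cdot[\cO(t)].
\end{equation}

\begin{proposition}\label{lifting}
Let $T$ be a finite connected complex, let $\eta\in K^0(T\times X)$ be holomorphic and zero on the slices, and let $k\ge0$. For all sufficiently large $a,d,t$ the following holds. Let $Z$ be a finite complex of dimension at most $k$, and let $F:Z\to\Map_\alpha$ satisfy
$$[F^*Q]=\alpha+g^*\eta\cdot[\cO(t)]$$
for some $g:Z\to T$. Then the image of $F$ in homology lies in that of $\Hol_\alpha$. If $r,s>m$, then $F$ is homotopic to a map into $\Hol_\alpha$.
\end{proposition}
\begin{proof}
Write $\xi+\eta=[F_1^*Q]-[F_2^*Q]=[V]-b$, where $V=F_1^*Q\oplus F_2^*S$ and $b$ is an integer. As $T$ is compact, $V$ is pulled back from an algebraic family of bundles over a scheme of finite type. There is then a $d_1\ge0$ such that, for $j\ge d_1$, all the $V_\tau(j)$ are globally generated and without higher cohomology; their spaces of sections form a vector bundle over $T$. Take $a\ge b$ with $2(a+r)>k+2m$, take $d,t\ge d_1+k+1$, and put
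$$A=\cO(t-d)^a,\qquad B=(V\oplus\cO^{a-b})(t).$$

Let $\cP_T\subset\cP^\tp_T$ be the spaces of pairs consisting of $\tau\in T$ and a holomorphic, or continuous, presentation $A\oplus\cO^N\to B_\tau$. They map to $\Hol_\alpha$ and to $\Map_\alpha$. The bundle $(A\oplus\cO^N)^*\otimes B_\tau$ is the twist by $\cO(k+1)$ of a globally generated bundle. By Theorem \ref{aumonier}, Proposition \ref{degree} and Lemma \ref{families}, the inclusion $\cP_T\to\cP^\tp_T$ is homologically $k$-connected, and is $k$-connected if $r,s>m$.

It therefore suffices to lift $F$ to $\cP^\tp_T$. The bundles $A\oplus F^*Q$ and $g^*B$ on $Z\times X$ have the same class, and their rank $a+r$ is in the stable range, so they are isomorphic. An isomorphism, together with the surjection $\cO^N\to F^*Q$, gives the lift.
\end{proof}

\begin{theorem}\label{general}
Let $\xi$ be an algebraic class of rank $r$ on $X$, and let $k\ge0$. For all sufficiently large $a,d,t$, the class $\alpha$ of \eqref{stabilised} has the following properties.

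(1) If $r,s>m$, a map $F:S^i\to\Map_\alpha$ with $1\le i\le k$ can be deformed into $\Hol_\alpha$ if and only if $[F^*Q]$ is holomorphic.

(2) Suppose that $X$ has property (H), for instance that it is a surface. Then $H_i(\Hol_\alpha)\to H_i(\Map_\alpha)$ is onto for $i\le k$. If $r,s>m$, every map from a finite complex of dimension at most $k$ to $\Map_\alpha$ can be deformed into $\Hol_\alpha$.
\end{theorem}
\begin{proof}
(1) The condition is necessary by definition. For each $i$, the holomorphic classes on $S^i\times X$ which vanish on the slices form a subgroup of the finitely generated group $K^{-i}(X)$. Choose finitely many generators for each $i\le k$. Let $T$ be the product of one sphere for each generator, and let $\eta$ be the sum of their pull-backs. Every element of these subgroups is then of the form $g^*\eta$, as one sees by choosing the degrees of the components of $g$. If $[F^*Q]$ is holomorphic, this applies to $([F^*Q]-\alpha)\cdot[\cO(-t)]$, and we use Proposition \ref{lifting}.

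(2) The component of zero in $\Map(X,\ZZ\times BU)$ is an $H$-space with finitely generated homotopy groups. It thus receives a $k$-connected map from a finite connected complex $T$. Let $\eta$ be the corresponding class, which is holomorphic by (H). For $\dim Z\le k$, every class on $Z\times X$ vanishing on the slices is of the form $g^*\eta$, and so Proposition \ref{lifting} applies to every $F$. Finally, each homology class of degree at most $k$ is carried by such a $Z$.
\end{proof}

Property (H) is also necessary, if the last conclusion is to hold for all $r,s>m$ and all $k$. Indeed, let $\eta\in K^0(Z\times X)$ vanish on the slices. For $r$ and $s$ large, $\alpha+\eta$ is the class of a map $Z\to\Map_\alpha$, and if this deforms into $\Hol_\alpha$ then $\eta$ is holomorphic.

\runin{iii) An obstruction from Hodge theory.}
The Hodge filtration is known to restrict the holomorphic classes; see for instance \cite{CL}. For a fixed Grassmannian this has the following consequence.

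\begin{proposition}
Suppose that $H^{\mu,\nu}(X)\ne0$ for some $\mu\ge\nu+3$, and that $r,s>m$. Let $i\in\{1,2\}$ have the parity of $\mu+\nu$. Then there is no class $\alpha$ for which $H_i(\Hol_\alpha;\QQ)\to H_i(\Map_\alpha;\QQ)$ is onto.
\end{proposition}
\begin{proof}
Put $2j=\mu+\nu+i$. Pull $\mathrm{ch}_j(Q)$ back by the evaluation $\Map_\alpha\times X\to Y$. The slant product with this class is a map
$$H_i(\Map_\alpha;\QQ)\to H^{\mu+\nu}(X;\QQ).$$
It is onto, by \eqref{stable} and because the Chern character is a rational isomorphism. On $\Hol_\alpha$ the evaluation is algebraic, so the slant product is a morphism of mixed Hodge structures
$$H_i(\Hol_\alpha;\QQ)\to H^{\mu+\nu}(X;\QQ)(j).$$
The source has only types $(-x,-y)$ with $0\le x,y\le i$ \cite[8.2.4]{D}. The image in $H^{\mu+\nu}(X)$ then has only types $(j-x,j-y)$, whose two indices differ by at most $2$. It cannot contain $H^{\mu,\nu}(X)$.
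\end{proof}

Thus on a smooth quintic threefold the holomorphic maps to these Grassmannians miss part of $H_1$, however large the degree. The direct analogue of Kirwan's theorem is false for general $X$, and some hypothesis on the source, as in Theorems \ref{main} and \ref{general}(2), is unavoidable.

\end{document}
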